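\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\P{\mathbb P}\def\E{\mathbb E}
\def\Box{\mathbb B}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A Stochastic Sandpile that fixates at its critical density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Stochastic Sandpile Model on $\Z^d$, in which a site holding at least $\kappa$ particles sends $\kappa$ of them to independent uniform sites within range $R$. Conservative lattice gases of this kind are expected to stay active at their critical density. We prove that this can fail. For every $\kappa\ge3$, in high dimension and for large $R$, the system started from Poisson particles fixates at the critical density, and the density of sites that never topple jumps there from a positive value to zero. The proof identifies the critical density with that of the driven-dissipative model and exhibits an energy barrier between the two phases. Its main tool is a concentration inequality for monotone systems whose law responds linearly to an external force.
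\end{abstract}

\maketitle

Mathematics Subject Classification: 60K35, 82C22, 82C26.

\section{Introduction}

Sandpiles were proposed in \cite{BTW} as systems that become critical without any parameter being tuned. The explanation given in \cite{DMVZ} is that a slowly driven finite pile settles at the critical point of a closed infinite system, in which the density is an ordinary parameter. It is therefore important to know what the closed system does exactly at that point.

We study this question for the Stochastic Sandpile Model (SSM), a variant of the model of \cite{Manna}. Every site of $\Z^d$ holds some particles. A site with at least $\kappa$ of them topples at rate one, sending $\kappa$ particles to independently chosen neighbors.

\medskip
{\bf Finite systems -} On a finite set, particles that exit are lost and a new one is added whenever the pile comes to rest. The \emph{density conjecture} predicts that the stationary density converges to the critical density of the infinite system. It fails for deterministic sandpiles on several graphs \cite{FLW}. For Activated Random Walks (ARW) on $\Z$ it was proved in \cite{HJJ}.

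\medskip
{\bf Infinite systems -} Start from independent Poisson($\zeta$) numbers of particles. The system \emph{fixates} if each site topples finitely often. This happens for $\zeta$ below a critical value $\zeta_c$ and not above it. Positivity of $\zeta_c$ was proved for $d=1$ in \cite{RS}, and in every dimension by Sidoravicius and Teixeira \cite{ST}, who allow any threshold $\kappa$. For $\kappa=2$, further bounds appear in \cite{PR,HHRR,CFT}.

Much less is known at $\zeta_c$. For ARW it is conjectured that there is no fixation at the critical density, see \cite{DRS} and \cite[Section 1.3]{Rolla}, and the SSM is expected to belong to the same universality class. Non-fixation is a theorem in solvable cases, such as totally asymmetric ARW on $\Z$ \cite{CRS} and the divisible sandpile with i.i.d.\ masses \cite{LMPU}. To our knowledge, the behavior at $\zeta_c$ has not been determined for any SSM with symmetric jumps.

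\medskip
{\bf Main results -} We let the neighbors of a site be all the sites within range $R$. For $\kappa\ge3$, $d\ge1000$ and $R$ large we show that
\begin{equation}\label{e:main}
\begin{array}{c}
\text{the SSM fixates at $\zeta=\zeta_c$, where a positive density of sites never topple,}\\
\text{while for every $\zeta>\zeta_c$ all sites topple infinitely often,}
\end{array}
\end{equation}
see Theorem~\ref{t:main}. In this sense the absorbing-state transition is discontinuous. In particular, the total activity at a site stays tight as $\zeta\uparrow\zeta_c$. Along the way we show that
\begin{equation}
\text{$\zeta_c$ is the stationary density of the finite system, up to a power-law error,}
\end{equation}
see Theorem~\ref{t:density}. So self-organization does find the critical density, but the Poisson system at that density is in its absorbing phase.

The result has limits. It does not cover nearest-neighbor jumps or low dimensions, and it makes no claim about the continuity of the density of unstable sites. The mechanism is absent for $\kappa=2$, so the conjecture for ARW and for the threshold-two SSM is not affected.

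\medskip
{\bf Overshoot and flatness -} Suppose that the neighbors of a site have emitted $h$ particles each. The site then holds a Poisson($\zeta+h$) number of particles, reduced modulo $\kappa$. As $h$ grows, the mean of this remainder tends to $(\kappa-1)/2$. For $\kappa\ge3$ it oscillates, so at certain levels of activity the system stores more than it can store in the long run. This overshoot acts as a surface tension: a droplet of high activity grows only if its interior releases mass.

At $\zeta_c$ the interior releases no mass on average, and we must show that its fluctuations cannot overcome the surface tension. Standard concentration inequalities do not apply, because one instruction can trigger an avalanche that crosses the whole droplet. We use instead the fact that a force shifts the law of the activity in an exactly linear way. In the theory of elastic interfaces this is the statistical tilt symmetry \cite{NF}, which was used rigorously for ground states in \cite{DEHP}. It lets us average out the sites one at a time, each along its own direction in the space of forces, see Lemma~\ref{l:average}.

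Droplets are then confined by a barrier, obtained by minimizing a deterministic energy over a sparse random obstacle. At low levels of activity we compare the dynamics with this barrier through the soft local times of \cite{PT}, which were brought to sandpiles in \cite{ST}.

\medskip
{\bf Organization -} Section~\ref{s:notation} defines the model and states the theorems. Section~\ref{s:overshoot} establishes the overshoot. Section~\ref{s:stationary} studies the finite system, assuming the Flatness Lemma~\ref{l:flat}. The two halves of \eqref{e:main} are proved in Sections~\ref{s:active} and~\ref{s:absorbing}. Sections~\ref{s:average} and~\ref{s:flat} prove the Flatness Lemma, and Section~\ref{s:other} comments on other models. The Appendix contains a regularity estimate for the barrier.

\section{Notation}\label{s:notation}

Let $\mathcal N=[-R,R]^d\cap\Z^d$, $N=|\mathcal N|$ and $Q(x,y)=N^{-1}1\{y-x\in\mathcal N\}$. We call $x$ and $y$ neighbors if $Q(x,y)>0$. In the SSM of range $R$, a site $x$ with at least $\kappa$ particles topples at rate one, sending $\kappa$ particles to independent sites with law $Q(x,\cdot)$. Under $\P_\zeta$ the initial configuration is i.i.d.\ Poisson($\zeta$).

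Radii are measured in units of $R$, so that $B(x,\ell)=\{y\in\Z^d:|y-x|<\ell R\}$, with the Euclidean norm. For a ball $V$ we let $Q_V$ be the restriction of $Q$ to $V$, and we put
\[
A=I-Q_V,\qquad G=A^{-1},\qquad \tau=G1 .
\]
We write $\partial V$ for the neighbors of $V$ outside $V$, $\mathsf Hw$ for the harmonic extension of a function $w$ on $\partial V$, and $\|\cdot\|$ for the supremum norm.

Constants $c,C$ depend only on $d$ and $\kappa$, and $R$ is always assumed large. We use the standard bound $Q^m(0,0)\le CN^{-1}m^{-d/2}$ for $m\ge1$. Together with optional stopping, it gives for $V=B(0,\ell)$
\begin{equation}\label{e:green}
G(x,x)\le1+\frac CN,\qquad \sum_yG(x,y)^2\le C,\qquad \frac{\ell^2-|x|^2/R^2}{d}\le\tau(x)\le C\ell^2 .
\end{equation}

\begin{theorem}\label{t:main}
Let $\kappa\ge3$ and $d\ge1000$. For all large $R$ there is $\zeta_c$, with $|\zeta_c-(\kappa-1)/2|\le C/N$, such that the following holds.
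\begin{enumerate}
\item If $\zeta\le\zeta_c$, the system fixates almost surely and $\P_\zeta[\text{the origin never topples}]\ge c$.
\item If $\zeta>\zeta_c$, almost surely every site topples infinitely often.
\end{enumerate}
\end{theorem}

When working in a ball of radius $\ell$ we always assume that $\ell\ge N^{1/13}$. We say that an event is \emph{very likely} if it fails with probability at most $C\exp\{-c\ell^{1/20}\}$. An intersection of polynomially many (in $\ell$) very likely events is very likely.

\begin{theorem}\label{t:density}
In the setting of Theorem~\ref{t:main}, let $\sigma$ be the stationary configuration of the driven-dissipative model on a ball of radius $\ell$. Then very likely $\|G(\sigma-\zeta_c)\|\le C\ell^{1/2}$.
\end{theorem}

\subsection{Diaconis-Fulton representation}

Attach to each site $y$ a stack of independent instructions $J_y(1),J_y(2),\dots$ with law $Q(y,\cdot)$, and let $n_{y,x}(k)=\#\{1\le j\le k:J_y(j)=x\}$. If each site $y$ emits $k(y)$ particles, starting from the configuration $\eta$, then the mass at $x$ is
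\[
m_k(x)=\eta(x)-k(x)+\sum_yn_{y,x}(k(y)).
\]
We say that $k\ge0$ is \emph{stable} at $x$ if $k(x)\in\kappa\Z$ and $m_k(x)\le\kappa-1$. A single jump from $x$ is \emph{legal} if the current $k$ is not stable at $x$.

Since $m_k(x)$ is nondecreasing in $k(y)$ for $y\neq x$, the minimum of two stable functions is stable. For the same reason we have the least action principle \cite{RS,FLP}:
\begin{equation}\label{e:least}
\begin{array}{c}
\text{if $v$ is stable on $V$ and a legal sequence stays below $v$ outside $V$,}\\
\text{then it stays below $v$ on $V$.}
\end{array}
\end{equation}
Indeed, the first jump to exceed $v$ would not be legal.

Let $u_V$ count the jumps made when $V$ is stabilized, and let $u=\sup_Vu_V$ be the \emph{odometer}. It is nondecreasing in $\eta$. Almost surely $u$ is either finite everywhere or infinite everywhere, so $\P_\zeta[u(0)<\infty]\in\{0,1\}$. The continuous-time system fixates exactly when $u$ is finite, and a site never topples exactly when $u$ vanishes there. See \cite[Section 3]{RS}, whose proofs apply to any $\kappa$ and $R$.

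When we work in a ball $V$, particles that enter from outside are included in $\eta$, and we allow any $\eta\in\Z^V$. Then
\begin{equation}\label{e:mass}
m_k=\eta-Ak+\Delta(k),\qquad \Delta(k)(x)=\sum_{y\in V}\big(n_{y,x}(k(y))-Q(y,x)k(y)\big).
\end{equation}
We call a random $k$ \emph{explorable} if it is produced by reading instructions one at a time from the bottom of the stacks, each decision depending only on what was read and on independent randomness. Least stable functions are explorable. The instructions above an explorable $k$ are again i.i.d.

\begin{lemma}\label{l:noise}
If $k,k'$ are explorable, $\varphi\in\R^V$ and $K,t\ge1$, then
\begin{equation}\label{e:noise1}
\P\big[\|k-k'\|\le K,\ |\ip\varphi{\Delta(k)-\Delta(k')}|>t\|\varphi\|_2\big]\le4e^{-ct^2/(K+t)} .
\end{equation}
Moreover, very likely $\|G(\Delta(k)-\Delta(k'))\|\le(\ell^{1/2}+\|k-k'\|)^{0.55}$.
\end{lemma}

\begin{proof}
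Explore $k$ and then $k'$. The new instructions read in the second stage are those between $k$ and $k\vee k'$. One read at $y$ adds to $\ip\varphi\Delta$ a centered term, bounded by $2\|\varphi\|_2$, with variance at most $Q_V\varphi^2(y)$. If $\|k-k'\|\le K$, these variances sum to at most $K\|\varphi\|_2^2$. Freedman's inequality \cite{Fr} thus controls $\Delta(k\vee k')-\Delta(k)$, and exchanging $k$ and $k'$ gives \eqref{e:noise1}. For the last claim take $\varphi=G(x,\cdot)$, and sum over $x$ and over dyadic $K\ge\ell^{1/2}$.
\end{proof}

\section{The overshoot}\label{s:overshoot}

Let $Z_s$ be Poisson($s$), and put $\bar\mu=(\kappa-1)/2$ and
\[
\mu(s)=\E[Z_s\bmod\kappa],\qquad f(s)=s-\mu(s)=\kappa\,\E\lfloor Z_s/\kappa\rfloor .
\]
The function $f$ increases strictly from $0$ to $\infty$. The mean mass kept by a site whose mean output is $h$ is
\[
\beta(h)=\mu(f^{-1}(h))=f^{-1}(h)-h .
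\]

\begin{lemma}\label{l:over}
We have $|\beta(h)-\bar\mu|\le Ce^{-ch}$. If $\kappa\ge3$, there is $h\ge1$ such that $\int_h^\infty(\beta-\bar\mu)>0$.
\end{lemma}

\begin{proof}
With $\omega=e^{2\pi i/\kappa}$, Fourier expansion gives
$\mu(s)-\bar\mu=\sum_{j=1}^{\kappa-1}e^{s(\omega^j-1)}/(\omega^{-j}-1)$, which proves the first claim. Since $f'=1-\mu'$,
\begin{equation}\label{e:over}
\int_{f(s)}^\infty(\beta-\bar\mu)=\int_s^\infty(\mu-\bar\mu)(1-\mu')
=-\sum_{j=1}^{\kappa-1}\frac{e^{s(\omega^j-1)}}{|1-\omega^j|^2}+\frac12(\mu(s)-\bar\mu)^2 .
\end{equation}
For large $s$ the terms $j=1$ and $j=\kappa-1$ dominate the sum. If $\kappa\ge3$ then $\omega$ is not real, and these terms form a damped oscillation. So \eqref{e:over} is positive for arbitrarily large $s$.
\end{proof}

\section{The stationary density}\label{s:stationary}

Let $V$ be a ball of radius $\ell$. We first work with random phases. Let $\vartheta(x)$, $x\in V$, be independent and uniform modulo $\kappa$, and in the definition of stability replace $k(x)\in\kappa\Z$ by $k(x)\equiv\vartheta(x)$. Write $v(\eta)$ for the least nonnegative stable function on $V$ in this model.

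Given $\alpha\ge0$, release $\alpha(x)$ walkers from each $x$, one after another. Each follows the first unread instruction at the site it occupies, until it leaves $V$. Let $l$ count the instructions read. Deleting these instructions and replacing $\vartheta$ by $\vartheta-l$ yields new stacks and phases with the original law. Let $v'$ denote least stable functions for them. A function $k$ is stable for $\eta$ in the new model if and only if $k+l$ is stable for $\eta+\alpha$ in the old one. Hence
\begin{equation}\label{e:ghost}
v(\eta+\alpha)-l\le v'(\eta),\qquad\text{with equality if }v(\eta+\alpha)\ge l .
\end{equation}

If $\eta\ge\kappa$, all jumps of the walkers are legal, so equality holds. Therefore the final configuration $\sigma=m_{v(\eta)}\in\{0,\dots,\kappa-1\}^V$ has the same law for all $\eta\ge\kappa$. This law is unchanged when we add a particle and topple, so it is the stationary law of the driven-dissipative model. Similar exact sampling statements appear in \cite{LL} for ARW and in \cite{CF} for $\kappa=2$. We put $\rho_V=\E\sigma$.

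\begin{lemma}\label{l:site}
For every $x\in V$ we have $|\rho_V(x)-\bar\mu|\le C/N$.
\end{lemma}

\begin{proof}
Take $\eta\equiv\kappa$. Let $M(k)$ be the mass at $x$ when $x$ emits $k\ge0$ particles and $V\setminus\{x\}$ is stabilized. Let $Y_j$ be the number of $k$ with $M(k)=j$. The process $M$ is independent of $\vartheta(x)$, and $\sigma(x)=M(k)$ for some $k\equiv\vartheta(x)$. So $\P[\sigma(x)=j]\le\E Y_j/\kappa$.

Adding a particle at $x$ turns $M$ into $M+1$. If we treat this particle as a walker, the argument above shows that $M+1$ consists of a stretch of values larger than $\kappa$, followed by a copy of $M$. Thus $(Y_j)_{j<\kappa}$ is a stationary sequence.

The law of large numbers for the stacks gives $M(k)/k\to-1/G(x,x)$. So the Ces\`aro means of $Y_j$ converge to $G(x,x)$, and $\E Y_j=G(x,x)$ by the ergodic theorem. By \eqref{e:green}, each of the $\kappa$ values of $\sigma(x)$ has probability at most $(1+C/N)/\kappa$.
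\end{proof}

The next lemma is the key estimate of the paper. We postpone its proof to Section~\ref{s:flat}.

\begin{lemma}[\bf Flatness Lemma]\label{l:flat}
Very likely $\|G(\sigma-\rho_V)\|\le C\ell^{1/2}$.
\end{lemma}

\begin{lemma}\label{l:force}
Fix $\eta\in\Z^V$, and let $q=G(\eta-\rho_V)$ and $e=C(\ell^{1/2}+\|q\|^{0.55})$. Very likely $v(\eta)\ge q-e$. If $\min q\ge e$, then very likely also $v(\eta)\le q+e$.
\end{lemma}

\begin{proof}
Take $\alpha=(\kappa-\eta)_+$ and $\tilde v=v(\eta+\alpha)-l$. By \eqref{e:mass},
\[
A\tilde v=\eta-\sigma+\Delta(v(\eta+\alpha))-\Delta(l).
\]
By Lemmas~\ref{l:flat} and~\ref{l:noise}, very likely $\|\tilde v-q\|\le C\ell^{1/2}+(\ell^{1/2}+\|\tilde v\|)^{0.55}$, and hence $\|\tilde v-q\|\le e$. Now apply \eqref{e:ghost}.
\end{proof}

We will use this lemma when $\eta$ consists of independent Poisson variables with means $z(x)\le\kappa$, together with the particles sent by a deterministic $w\ge0$ on $\partial V$. Such an $\eta$ is independent of the stacks in $V$. By Bernstein's inequality and \eqref{e:green}, very likely
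\begin{equation}\label{e:bernstein}
\|G\eta-Gz-\mathsf Hw\|\le C(\ell^{1/2}+\|w\|^{0.55}).
\end{equation}

We can now construct the limiting density. It is identified with $\zeta_c$ in Sections~\ref{s:active} and~\ref{s:absorbing}, after which Theorem~\ref{t:density} follows from Lemma~\ref{l:flat} and the next statement.

\begin{proposition}\label{p:limit}
There is $\zeta_s$, with $|\zeta_s-\bar\mu|\le C/N$, such that $\|G(\rho_V-\zeta_s)\|\le C\ell^{1/2}$ for every ball $V$ of radius $\ell$.
\end{proposition}

\begin{proof}
Let $U=B(0,4\ell)$, let $V\subset U$ be a ball of radius between $\ell$ and $2\ell$, and put $D=G_V(\rho_U-\rho_V)$. We claim that
\begin{equation}\label{e:nested}
\|D\|\le C\ell^{1/2}.
\end{equation}
Put $K=\lceil4\|D\|+\ell^{3/4}\rceil$ and $e=\lceil C(\ell^{1/2}+K^{0.55})\rceil$. Stabilize $U$ with Poisson($\rho_U$) particles and boundary data $K$. By Lemma~\ref{l:force} and \eqref{e:bernstein}, very likely the result is within $e$ of $K$. Its restriction to $V$ is the least stable function for its own values on $\partial V$. It therefore lies between the least stable functions on $V$ with boundary data $K-e$ and $K+e$. By the same lemma, these are very likely within $Ce$ of $K+D$. So $\|D\|\le Ce$, which gives \eqref{e:nested}.

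Let $g$ be the probability vector $G_{B(0,\ell)}(0,\cdot)/\tau_{B(0,\ell)}(0)$, and let $\zeta_\ell=\ip g{\rho_{B(0,\ell)}}$. Applying \eqref{e:nested} at the center of $B(y,\ell)$ gives
\[
\Big|\sum_zg(z)\rho_U(y+z)-\zeta_\ell\Big|\le C\ell^{-3/2}\qquad\text{for }y\in B(0,2\ell).
\]
Next let $r\in[\ell,2\ell]$ and $V=B(0,r)$. Apply \eqref{e:nested} to the ball $V+z$ at the point $x+z$, and average over $z$ with the weights $g$. This gives
\[
|G_V\rho_V(x)-\zeta_\ell\tau_V(x)|\le C\ell^{1/2}\qquad\text{for }x\in V .
\]
In particular $|\zeta_r-\zeta_\ell|\le C\ell^{-3/2}$. So $\zeta_\ell$ converges to a limit $\zeta_s$ at rate $\ell^{-3/2}$, and the bound follows. The estimate on $\zeta_s$ comes from Lemma~\ref{l:site}.
\end{proof}

In the true model all phases are zero. We now show that they are randomized by the bottom of the stacks.

\begin{lemma}\label{l:phase}
There is an explorable $l$, very likely bounded by $\ell^{1/2}$, with the following property. Up to total variation distance $C\exp\{-c\ell^{1/4}\}$, the vector $l\bmod\kappa$ is uniform and independent of $m_l-\eta$.
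\end{lemma}

\begin{proof}
Let $t=\ell^{1/4}$. From each $x\in V$ release Poisson($t$) walkers that make one step and Poisson($t$) walkers that make two. Stop any walker that leaves $V$, and let $l$ count the instructions read. Each $l(x)$ is Poisson with mean at most $3t$.

The pairs $(x,z)$ of starting and ending points form a Poisson process, which determines $m_l-\eta$. Given these pairs, $l$ is a known vector plus $\sum\delta_y$, where $y$ runs over the intermediate sites, and these are independent.

Consider a pair of neighbors $(x,z)$ with $x\in V$. It has intensity at least $t/N$. With conditional probability at least $1/2$ there is no intermediate site, and each common neighbor $y\in V$ has conditional probability at least $1/(3N)$. Let $\chi$ be a character of $(\Z/\kappa\Z)^V$ with support $S$. The squared modulus of the factor that this pair contributes to the conditional mean of $\chi(l)$ is then at most
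\[
1-cN^{-1}\#\{y\in S:y\text{ is a neighbor of both $x$ and $z$}\}.
\]
Each $y\in V$ is a common neighbor of at least $cN^2$ such pairs. By the Poisson formula, the conditional mean of $\chi(l)$ has expected squared modulus at most $e^{-ct|S|}$. The sum over nontrivial $\chi$ is at most $(1+\kappa e^{-ct})^{|V|}-1$, and Plancherel's identity concludes the proof.
\end{proof}

\begin{proposition}\label{p:ball}
Consider the true model in $V$, with Poisson($\zeta$) particles, $\zeta\le\kappa$, and deterministic boundary data $w\ge0$. Let
\[
p=\mathsf Hw+(\zeta-\zeta_s)\tau,\qquad e=C\big(\ell^{1/2}+(\|w\|+|\zeta-\zeta_s|\ell^2)^{0.55}\big).
\]
Very likely, every stable $k$ with $k\ge\ell^{1/2}$ on $V$ satisfies $k\ge p-e$. If $\min p\ge e$, then very likely there is a stable $k$ with $k\le p+e$.
\end{proposition}

\begin{proof}
Take $l$ from Lemma~\ref{l:phase}. A function $k\ge l$ is stable if and only if $k-l$ is stable for the configuration $m_l$, the phases $-l$ and the instructions above $l$. Up to the error in total variation, this is the model with random phases. By \eqref{e:mass} and Lemma~\ref{l:noise}, very likely $\|Gm_l-G\eta\|\le C\ell^{1/2}$. We conclude by \eqref{e:bernstein}, Proposition~\ref{p:limit} and Lemma~\ref{l:force}.
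\end{proof}

\section{The active phase}\label{s:active}

We show that a large enough droplet grows forever when $\zeta>\zeta_s$. In this section $R$ and $\zeta$ are fixed.

\begin{proof}[Proof of Theorem~\ref{t:main}(2), with $\zeta_s$ in place of $\zeta_c$]
By monotonicity we may assume that $\zeta\le\kappa$. By Borel--Cantelli, almost surely the following hold for all large integers $r$:
\begin{itemize}
\item the first conclusion of Proposition~\ref{p:ball}, in $B(0,r)$ with $w=0$;
\item $|n_{y,x}(k)-k/N|\le r^{0.55}$ for all neighbors $x,y\in B(0,3r)$ and all $k\le r$.
\end{itemize}
Add some particles at the origin, and suppose that the resulting odometer $u$ is finite. Then $u$ is stable for the original configuration as well. We claim that for large $r$,
\begin{equation}\label{e:grow}
u\ge r^{1/2}\text{ on }B(0,r)\quad\text{implies}\quad u\ge(r+1)^{1/2}\text{ on }B(0,r+1).
\end{equation}

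Let $s=r^{0.15}$. By the first property and \eqref{e:green}, on $B(0,r-s)$ we have
\[
u\ge(\zeta-\zeta_s)rs/d-Cr^{1.1}\ge r .
\]
Put $\hat u=u\wedge r$. Stability and the second property give $\hat u\ge Q\hat u-Nr^{0.55}-\kappa$ on $B(0,2r)$. We iterate this inequality $m=\lceil s^2\rceil$ times. By the central limit theorem, a walk started in $B(0,r+1)$ lies in $B(0,r-s)$ at time $m$ with probability at least $c$. So on $B(0,r+1)$ we have $\hat u\ge cr-m(Nr^{0.55}+\kappa)\ge cr/2$, which proves \eqref{e:grow}.

As the number of added particles grows, $u$ tends to infinity at every site. So for a large enough number the hypothesis of \eqref{e:grow} holds for some large $r$, and induction gives $u(0)=\infty$. Hence there is a deterministic number of extra particles that prevents fixation with positive probability. Adding them gives a law that is absolutely continuous with respect to $\P_\zeta$, and the zero-one law completes the proof.
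\end{proof}

\section{The absorbing phase at criticality}\label{s:absorbing}

In this section $\zeta=\zeta_s$. We fix a large box $\Box$ and bound $u_\Box$ by a barrier, uniformly in $\Box$. Put
\[
h_0=N^{1/12},\qquad\delta=h_0^{-2},\qquad\gamma=\frac1{200d}.
\]

\subsection{Soft local times}

Let $\Pi_x$, $x\in\Z^d$, be independent Poisson processes of rate one, independent of $\eta$. We stabilize $\Box$ by legal jumps, made one at a time in a fixed order of priority, and we keep track of a function $S$ that starts at zero. To make a jump from $y$, raise $S$ at speed $Q(y,\cdot)$ until some $\Pi_x(S(x))$ increases. The particle then goes to that site $x$.

Given the past, the duration of the jump is Exp(1), its destination has law $Q(y,\cdot)$, and the two are independent, see \cite{PT} or \cite[Appendix]{ST}. After completing the stacks with independent instructions and durations, we have thus realized the representation of Section~\ref{s:notation}.

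At any given moment, let $k(y)$ be the number of jumps started at $y$ and $t(y)$ the time spent on them. Then
\begin{equation}\label{e:soft}
S=Qt,\qquad k(y)\le F_y(S(y)),\qquad\text{where }F_y(s)=\kappa\Big\lfloor\frac{\eta(y)+\Pi_y(s)}\kappa\Big\rfloor .
\end{equation}
The functions $F_y$ are independent and $\E F_y(s)=f(\zeta+s)$.

\subsection{Good sites}

Call $x\in\Box$ \emph{regular} if both of the following hold.
\begin{enumerate}
\item[(R1)] At all times when $Qk(x)\le4h_0$, we have $S(x)\le Qk(x)+\delta/3$.
\item[(R2)] For every function $\Psi$ with $0\le\Psi\le4h_0$ on $x+2\mathcal N$, where $2\mathcal N=\mathcal N+\mathcal N$,
\[
\sum_yQ(x,y)F_y(Q\Psi(y))\le\sum_yQ(x,y)f(\zeta+Q\Psi(y)+\delta)+\delta/3 .
\]
\end{enumerate}

\begin{lemma}\label{l:regular}
A site is regular except with probability at most $\exp\{-N^{1/2}\}$.
\end{lemma}

\begin{proof}
The successive jumps from $x+\mathcal N$ have independent Exp(1) durations, and (R1) concerns the first $4Nh_0$ of them. So (R1) fails with probability at most $\exp\{-cN\delta^2/h_0\}=\exp\{-cN^{7/12}\}$. By Bernstein's inequality, the same bound holds for the probability that $\sum_yQ(x,y)F_y(s_y)$ exceeds its mean by $\delta/3$, for any fixed $s_y\le5h_0$.

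It remains to find a small family of such vectors $s$, and we use Maurey's sampling method. Let $m=(h_0/\delta)^2\log^2N=N^{1/2}\log^2N$. Given $\Psi$, form a set $E$ by including each $z\in x+2\mathcal N$ independently with probability $m\Psi(z)/(4h_0N)$. With positive probability $|E|\le Cm$ and
\[
s_y=\frac{4h_0}m\,|E\cap(y+\mathcal N)|+\frac\delta2\ \in\ [Q\Psi(y),Q\Psi(y)+\delta]\qquad\text{for all }y\in x+\mathcal N .
\]
There are at most $\exp\{Cm\log N\}$ sets of this size, so a union bound applies.
\end{proof}

For $h\in\{h_0,2h_0,4h_0,\dots\}$, put $\ell=h^{1-\gamma}$ and $M=\lceil h^{1-4\gamma}\rceil$. Note that $\ell\ge N^{1/13}$. Pave $\Z^d$ with cubes of side $\lceil h^{1-5\gamma}\rceil R$. Call $y\in\Box$ \emph{$h$-good} if both of the following hold.
\begin{enumerate}
\item[(G1)] Let $w$ be any function on $\partial B(y,\ell)$ that is constant on each cube, with values in $M\Z\cap[h/2,4h]$. Then there is a function $v$, stable on $B(y,\ell)$ with boundary data $w$, such that $v(y)\le\mathsf Hw(y)+M$.
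\item[(G2)] For $z\in B(y,2\ell)$ and $s\le4h$, we have $\eta(z)+\Pi_z(s)\le s+M/2$. For $j\le4h$, the first $j$ jumps from $y$ last at most $j+M$.
\end{enumerate}
There are at most $\exp\{Ch^{1/50}\log h\}$ functions $w$ in (G1). By Proposition~\ref{p:ball} and Poisson tail bounds, $y$ fails to be $h$-good with probability at most $C\exp\{-h^{1/25}\}$.

Let $h_y$ be the largest $h$ for which $y$ is not $h$-good. If there is none, put $h_y=0$ when $y$ is regular and $h_y=h_0$ otherwise. Then
\begin{equation}\label{e:rare}
N\,\E[h_y^d]\to0\quad\text{as }R\to\infty,\text{ uniformly in $y$ and $\Box$.}
\end{equation}

\subsection{The barrier}

For $h\ge1$ define
\[
b(h)=\beta(h-\delta)-\bar\mu-2\max(h,h_0/4)^{-1-\gamma}.
\]
By Lemma~\ref{l:over} and the bound $|\zeta-\bar\mu|\le C/N$, we have $|b(h)|\le Ch^{-1-\gamma}$ and
\begin{align}
b(h)&\le\beta(h-\delta)-\zeta-2\delta&&\text{for }h\le4h_0,\label{e:low}\\
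b(h)&\le-h^{-1-\gamma}&&\text{for }h\ge h_0/4.\label{e:high}
\end{align}
As $R\to\infty$, $\int_1^hb$ converges to $\int_1^h(\beta-\bar\mu)$ uniformly in $h$. By Lemma~\ref{l:over}, the infimum of the limit is smaller than its value at infinity. This is the only place where we use $\kappa\ge3$.

So we can choose a primitive $W$ of $b$ on $[1,\infty)$ and a point $h_*$ such that
\begin{equation}\label{e:well}
0\le W\le C,\qquad W(h_*)=0,\qquad W\ge c_0\text{ on }[h_1,\infty),
\end{equation}
where $c_0>0$ and $h_1$ do not depend on $R$. Define the obstacle and the energy by
\[
O(x)=h_*\vee\max_{y\in\Box}\Big(8h_y-\frac{|x-y|_\infty}R\Big),\qquad
\mathcal E(\Psi)=\frac14\sum_{x,y}Q(x,y)(\Psi(x)-\Psi(y))^2+\sum_xW(\Psi(x)).
\]
We have $\mathcal E(O)\le CN\sum_{y\in\Box}h_y^d$.

Let $\Psi$ minimize $\mathcal E$ among all functions $\Psi\ge O$ on $\Z^d$. A minimizing sequence has bounded increments and exceeds $h_1$ at a bounded number of sites, so it is uniformly bounded. Hence a bounded minimizer exists, by Fatou's lemma. It satisfies
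\begin{equation}\label{e:super}
Q\Psi-\Psi\le b(\Psi),\qquad\text{with equality where }\Psi>O .
\end{equation}
By \eqref{e:well},
\begin{equation}\label{e:few}
\#\{x:\Psi(x)\ge h_1\}\le CN\sum_{y\in\Box}h_y^d .
\end{equation}
The following regularity estimate is proved in the Appendix.

\begin{lemma}\label{l:lip}
There is $C_1$, independent of $R$, such that $|\Psi(x)-\Psi(y)|\le C_1$ for all neighbors $x,y$.
\end{lemma}

\begin{proposition}\label{p:barrier}
At all times $S<Q\Psi$ on $\Box$.
\end{proposition}

\begin{proof}
Otherwise consider the first time at which $S(x)=Q\Psi(x)$ for some $x\in\Box$. At this time $S\le Q\Psi$ on $\Box$, and $k=0$ outside $\Box$. We show that in fact $S(x)<Q\Psi(x)$.

Suppose first that $Q\Psi(x)\le3h_0$. By Lemma~\ref{l:lip}, $\Psi\le4h_0$ on $x+2\mathcal N$. Since $\Psi(x)\ge8h_x$, the site $x$ is regular. For $y\in x+\mathcal N$, \eqref{e:super} and \eqref{e:low} give
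\[
\zeta+Q\Psi(y)+\delta\le\Psi(y)-\delta+\beta(\Psi(y)-\delta)=f^{-1}(\Psi(y)-\delta).
\]
By \eqref{e:soft} and (R2), $Qk(x)\le Q\Psi(x)-2\delta/3$. Then (R1) gives $S(x)\le Q\Psi(x)-\delta/3$.

Suppose now that $Q\Psi(x)>3h_0$. Since $S=Qt$, it suffices to show that $t(y)<\Psi(y)$ for every neighbor $y\in\Box$ of $x$. Choose $h=2^jh_0$, $j\ge0$, with $h\le\Psi(y)<2h$. Since $\Psi(y)\ge8h_y$, the site $y$ is $h$-good.

By Lemma~\ref{l:lip}, $\Psi$ lies in $[3h/4,3h]$ on $B(y,2\ell)$ and varies by at most $M$ on each cube. So there is a function $w$ as in (G1) with $\Psi+M\le w\le\Psi+3M$. By \eqref{e:soft} and (G2), we have $k\le Q\Psi+M/2\le w$ on $\partial B(y,\ell)$. The least action principle \eqref{e:least} and (G1) now give
\[
k(y)\le\mathsf Hw(y)+M\le\mathsf H\Psi(y)+4M .
\]
By \eqref{e:super}, \eqref{e:high} and \eqref{e:green},
\[
\mathsf H\Psi(y)\le\Psi(y)-ch^{-1-\gamma}\ell^2=\Psi(y)-ch^{1-3\gamma}\le\Psi(y)-6M .
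\]
So $k(y)\le\Psi(y)-2M$, and (G2) gives $t(y)\le\Psi(y)-M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Proposition~\ref{p:barrier}, Lemma~\ref{l:lip} and \eqref{e:soft}, we have $u_\Box(x)=0$ whenever $\Psi(x)<h_1$ and $\eta(x)+\Pi_x(h_1+C_1)<\kappa$. The last event has probability at least some $c_1>0$ that does not depend on $R$. By \eqref{e:few} and \eqref{e:rare}, for large $R$,
\[
\frac1{|\Box|}\sum_{x\in\Box}\P_{\zeta_s}[u_\Box(x)=0]\ge c_1/2\qquad\text{for every box }\Box .
\]
If $B(x,r)\subset\Box$, the term indexed by $x$ is at most $\P_{\zeta_s}[u_{B(0,r)}(0)=0]$. Letting $\Box\uparrow\Z^d$ and then $r\to\infty$, we obtain $\P_{\zeta_s}[u(0)=0]\ge c_1/2$.

By the zero-one law the system fixates at $\zeta_s$. By monotonicity both conclusions hold for all $\zeta\le\zeta_s$. Together with Section~\ref{s:active}, this proves the theorem with $\zeta_c=\zeta_s$.
\end{proof}

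\section{Averaging in changing directions}\label{s:average}

The next lemma resembles the bounded differences inequality, but it assumes no bound on the change of $T$ when one coordinate is resampled. We only ask that this change can be compensated by a force.

\begin{lemma}\label{l:average}
Let $V$ be finite, $\varphi\in(0,\infty)^V$, and let $\omega=(\omega_y)_{y\in V}$ be independent random elements. Let $T(z,\omega)$ be measurable and nondecreasing in $z\in\R^V$, with $T(z,\omega)-\ip\varphi z$ bounded. Assume the following.
\begin{enumerate}
\item[(a)] For each $z_0\in\R^V$ there is a map $\pi$, acting on each $\omega_y$ separately and preserving its law, such that $T(z+z_0,\omega)=T(z,\pi\omega)+\ip\varphi{z_0}$ for all $z,\omega$.
\item[(b)] For each $y$ there is a nonzero vector $a_y\ge0$ such that $T(z,\omega')\le T(z+a_y,\omega)$ whenever $\omega$ and $\omega'$ differ only at $y$.
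\end{enumerate}
Then
\[
\P\big[|T(0)-\E T(0)|>t\big]\le2\exp\Big\{-\frac{2t^2}{\sum_y\ip\varphi{a_y}^2}\Big\}.
\]
\end{lemma}

\begin{proof}
Fix $y$, write $\lambda=\ip\varphi{a_y}$, and let $\E_y$ denote integration over $\omega_y$. Define
\[
h(z,r)=\sup\{t:T(z+ta_y)\le r\},\qquad\bar h=\E_yh,\qquad\bar T(z)=\inf\{r:\bar h(z,r)>0\}.
\]
The functions $h$ and $\bar h$ are finite, nonincreasing in $z$ and nondecreasing in $r$. They decrease by $t$ when $z$ is moved by $ta_y$.

We first check that $\bar T$ satisfies the hypotheses of the lemma. Monotonicity and boundedness are clear. Conditions (a) and (b) read
\[
h(z+z_0,r;\omega)=h(z,r-\ip\varphi{z_0};\pi\omega),\qquad h(z,r;\omega')\ge h(z+a_{y'},r;\omega),
\]
where $\omega$ and $\omega'$ differ only at $y'$. For $y'\neq y$ both relations are preserved by $\E_y$, and so they pass to $\bar T$. Moreover $\bar T$ does not depend on $\omega_y$, nor on any coordinate on which $T$ does not depend.

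Write $h_0=h(0,0)$ and $\bar h_0=\bar h(0,0)$. For every $t$,
\[
\{T(ta_y)<0\}\subset\{h_0\ge t\},\qquad\{h_0>t\}\subset\{T(ta_y)\le0\},
\]
and the same inclusions hold for $\bar T$ and $\bar h_0$. By (a), $T(ta_y)$ has the law of $T(0)+\lambda t$, and likewise for $\bar T$. Therefore
\begin{equation}\label{e:laws}
T(0)\overset d=-\lambda h_0\qquad\text{and}\qquad\bar T(0)\overset d=-\lambda\bar h_0=-\lambda\,\E_yh_0 .
\end{equation}
By (b) at the site $y$, the oscillation of $h_0$ in $\omega_y$ is at most one. So \eqref{e:laws} and Hoeffding's lemma give, for all $s\in\R$,
\[
\E T(0)=\E\bar T(0),\qquad\E e^{sT(0)}\le e^{s^2\lambda^2/8}\,\E e^{s\bar T(0)} .
\]
We repeat this for every $y\in V$. The last function obtained is deterministic, and Chernoff's bound finishes the proof.
\end{proof}

\section{Proof of the Flatness Lemma~\ref{l:flat}}\label{s:flat}

Fix $x_0\in V$ and put $m=\lceil\ell^{1/2}\rceil$, $\psi=Q_V^m(x_0,\cdot)$ and $\varphi=G\psi$. Then
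\[
G\sigma(x_0)=\sum_{i<m}Q_V^i\sigma(x_0)+\ip\varphi\sigma,
\]
and the first term lies in $[0,\kappa m]$. We also have
\begin{equation}\label{e:phi}
\sum_y\varphi(y)\le C\ell^2,\qquad\|\varphi\|_2^2\le\sum_{i,j\ge m}Q^{i+j}(0,0)\le C\ell^{1-d/4}\le C\ell^{-249}.
\end{equation}
It therefore suffices to show that $\ip\varphi\sigma$ is very likely within $C$ of a deterministic number.

Lemma~\ref{l:average} does not apply directly, because $n_{y,x}(k)-k/N$ is unbounded in $k$. We apply it to an auxiliary model in which the stacks slowly forget their past, and then we compare the two models. Put
\[
\Lambda=\lceil\ell^{14}\rceil,\qquad H=\lceil\ell^{90}\rceil,\qquad\varepsilon=2N\Lambda H^{-1/3}\le C\ell^{-3}.
\]

\medskip
\emph{The auxiliary model.} Extend the stacks to i.i.d.\ sequences indexed by $\Z$. For neighbors $y,x\in V$, let $\xi(j)=1\{J_y(j)=x\}-1/N$ and
\[
P_{y,x}(k)=\frac kN+\sum_{i=0}^{H-1}\Big(1-\frac iH\Big)\xi(k-i),\qquad I_{y,x}(k)=\max_{j\le k}P_{y,x}(j).
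\]
The function $I_{y,x}$ is nondecreasing, and $I_{y,x}(k)$ depends only on the instructions up to $k$. The difference $I_{y,x}(k)-k/N$ is bounded by $H$ and commutes with shifts of the stack.

Let $\theta_y$ and $U_y$ be independent and uniform on $[0,1)$, and put $\omega_y=(J_y,\vartheta(y),\theta_y,U_y)$. For $z\in\R^V$ and $k\in\Z^V$, define
\[
r_k(x)=z(x)+U_x-A(k+\theta)(x)+\sum_{y\in V\cap(x+\mathcal N)}\Big(I_{y,x}(k(y))-\frac{k(y)}N\Big).
\]
Call $k$ \emph{admissible} if $k\equiv\vartheta$ and $r_k\le\kappa-1$. Since $r_k(x)$ is nondecreasing in $k(y)$ for $y\ne x$, the admissible functions are closed under minima. Since the last sum is bounded, they exist and are bounded below. Let $k^*$ be the least one. Minimality gives $r_{k^*}>-1$. Put
\[
T(z,\omega)=\ip\psi{k^*+\theta}=\ip\varphi{A(k^*+\theta)} .
\]
Then $T$ is nondecreasing in $z$, and $T-\ip\varphi z$ is bounded.

To check (a), write $z_0=Ag$. Adding $z_0$ to $z$ is the same as subtracting $g$ from the real heights $k+\theta$. This replaces $\theta_y$ by the fractional part of $\theta_y-g(y)$, and it shifts the stack and the phase at $y$ by the integer part. The law of $\omega_y$ is preserved, and $\ip\psi g=\ip\varphi{z_0}$.

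To check (b), take an admissible $k$ and replace $\omega_y$ by $\omega_y'$. Move $k(y)+\theta_y$ down to the nearest real height allowed by $\omega'_y$, which is at distance at most $\kappa$. This does not increase $\ip\psi{k+\theta}$. It increases $r_k$ by at most $a_y=(2H+\kappa+1)1_{V\cap(y+\mathcal N)}$. Since $Q_V\varphi\le\varphi$,
\[
\sum_y\ip\varphi{a_y}^2\le CH^2N^2\|\varphi\|_2^2\le C\ell^{-43}.
\]
Let $T'$ be defined like $T$ but without the constraint $k\equiv\vartheta$. The same argument applies to it. By Lemma~\ref{l:average},
\begin{equation}\label{e:TT}
T(0)-T'(0)\text{ is very likely within $2$ of a deterministic number.}
\end{equation}

\medskip
\emph{Comparison with the sandpile.} From now on $z=0$. Let $k^\circ$ be the least $k\in\Z^V$ with $r_k-U\le\kappa+2$, and write $r^\circ=r_{k^\circ}$. We have $k^\circ\le k^*$ and $\|k^\circ\|\le CHN\ell^2$. Minimality gives $r^\circ-U>\kappa+1$.

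The event $\{k^\circ=k\}$ depends only on $\theta$ and on the instructions up to $k$. So, given these data, the instructions above $k^\circ$ and the phases $\vartheta-k^\circ$ form a fresh copy of the model of Section~\ref{s:stationary}, and $U$ is still uniform. Write $n'$ for the counts in this copy. Put
\[
\eta^\pm=\lceil r^\circ\pm\varepsilon\rceil\in[\kappa,\kappa+4],
\]
and let $v^\pm$ and $\sigma^\pm$ be the corresponding least stable functions and final configurations in this copy. Each of $\sigma^+$ and $\sigma^-$ has the law of $\sigma$.

The variables $\eta^+(x)-\eta^-(x)$ are conditionally independent Bernoulli($2\varepsilon$). By \eqref{e:phi}, Hoeffding's inequality and Lemma~\ref{l:noise}, very likely
\begin{equation}\label{e:errors}
\ip\varphi{\eta^+-\eta^-}\le1,\qquad\|v^\pm\|\le C\ell^2\le\Lambda,\qquad|\ip\varphi{\Delta(v^\pm)}|\le1 .
\end{equation}

Next, observe that
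\[
P_{y,x}(k)-P_{y,x}(k-1)=1\{J_y(k)=x\}-\frac1H\sum_{i=1}^H\xi(k-i).
\]
Very likely the following two statements hold for all neighbors $y,x\in V$ and throughout the range $|k|\le CHN\ell^2$. The last average is at most $H^{-1/3}$ in absolute value, and every $\Lambda$ consecutive instructions at $y$ include one that points to $x$.

In that case $P_{y,x}(k)>P_{y,x}(k-\Lambda)$. The maximum defining $I_{y,x}(k)$ is always attained within $2HN$ of $k$, so it is then attained within $\Lambda$ of $k$. Hence $0\le I_{y,x}-P_{y,x}\le\Lambda H^{-1/3}$. It follows that for all $j\in\{0,\dots,\Lambda\}^V$ and $x\in V$,
\[
\Big|r_{k^\circ+j}(x)-\Big(r^\circ(x)-j(x)+\sum_{y\in V}n'_{y,x}(j(y))\Big)\Big|\le\varepsilon .
\]
Thus $k^\circ+v^+$ is admissible, so $k^*-k^\circ\le v^+\le\Lambda$. The same inequality then shows that $k^*-k^\circ$ is stable for $\eta^-$. We conclude that
\[
v^-\le k^*-k^\circ\le v^+ .
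\]

By \eqref{e:mass}, $\ip\psi{v^\pm}=\ip\varphi{\eta^\pm-\sigma^\pm+\Delta(v^\pm)}$. With $\Gamma=\ip\psi{k^\circ+\theta}+\ip\varphi{\eta^-}$, \eqref{e:errors} gives
\[
\Gamma-\ip\varphi{\sigma^-}-2\le T(0)\le\Gamma-\ip\varphi{\sigma^+}+2 .
\]
The same argument applies to $T'$, with the same $k^\circ$ and the same $\Gamma$. Without the phase constraint the final configuration is identically $\kappa-1$. Subtracting, we find that very likely
\[
\ip\varphi{\kappa-1-\sigma^-}-4\le T(0)-T'(0)\le\ip\varphi{\kappa-1-\sigma^+}+4 .
\]
By \eqref{e:TT}, there is a deterministic number $s$ such that very likely $\ip\varphi{\sigma^+}\le s+6$ and $\ip\varphi{\sigma^-}\ge s-6$. Both configurations have the law of $\sigma$, and the lemma follows.\qed

\section{Other models}\label{s:other}

For $\kappa=2$ the quantity in \eqref{e:over} equals $e^{-4s}/8-e^{-2s}/4$, which is always negative. There is then no barrier in the mean-field description. This is consistent with the conjecture that the standard model stays active at $\zeta_c$.

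The bound $d\ge1000$ comes from the crude truncation of the stacks in Section~\ref{s:flat}, and we have not tried to optimize it. The barrier only needs the error in Theorem~\ref{t:density} to be a smaller power of $\ell$ than $\ell$ itself. We expect this to hold for all $d\ge3$, since the norm $\|G(x,\cdot)\|_2$ suggested by Lemma~\ref{l:average} is of order at most $\ell^{1/2}$ there.

The overshoot does not depend on the shape of the neighborhood. We therefore also expect Theorem~\ref{t:main} to hold for nearest-neighbor jumps when $\kappa\ge3$ and $d$ is large. Our proof does not give this, because its constants depend on $d$.

\appendix
\section*{Appendix}
\renewcommand{\thetheorem}{A.\arabic{theorem}}\setcounter{theorem}{0}
\renewcommand{\theequation}{A.\arabic{equation}}\setcounter{equation}{0}

We prove Lemma~\ref{l:lip}, which is a discrete analogue of the gradient bounds of \cite{BCN}. We use only \eqref{e:super}, the bounds $\Psi\ge O\ge1$ and $|b(h)|\le Ch^{-1-\gamma}$, the boundedness of $\Psi$, and the fact that $|O(x)-O(y)|\le|x-y|_\infty/R$. These imply that $|Q\Psi-\Psi|\le C$ everywhere.

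For neighbors $x,y$ and $r\ge C$ we have the standard difference estimate
\begin{equation}\label{e:diff}
|\Psi(x)-\Psi(y)|\le\frac Cr\operatorname*{osc}_{B(x,2r)}\Psi+Cr\sup_{B(x,r)}|Q\Psi-\Psi| .
\end{equation}
To see that it is uniform in $R$, couple walks from $x$ and $y$ by reflection in each coordinate. Their meeting time $\mathcal T$ satisfies $\P[\mathcal T>m]\le Cm^{-1/2}$, so $\E[\mathcal T\wedge r^2]\le Cr$. By Doob's inequality, one of them leaves $B(x,r)$ before time $\mathcal T\wedge r^2$ with probability at most $C/r$. Optional stopping gives \eqref{e:diff}.

\begin{lemma}\label{l:harnack}
For each $\epsilon\in(0,1)$ there is $c_\epsilon>0$ such that the following holds for all $t\ge0$ and all $r,s\ge1/c_\epsilon$. If $\Psi\ge t$ on $B(z,5r)$ and $\Psi\ge t+sr$ on $B(z,\epsilon r)$, then $\Psi\ge t+c_\epsilon sr$ on $B(z,3r)$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $\epsilon$. With $\lambda=d/\epsilon^2$, let
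\[
g(x)=sr\big(e^{-\lambda|x-z|^2/(rR)^2}-e^{-16\lambda}\big).
\]
By Taylor's formula, $Qg\ge g$ on the annulus $B(z,4r)\setminus B(z,\epsilon r)$. From any point of this annulus, a step of the walk increases $g$ by an amount in $[cs,Cs]$ with probability at least $c$.

Let $\Theta$ be the continuous convex function that vanishes on $(-\infty,0]$ and has derivative $1-\frac12(1+a)^{-\gamma}$ at $a>0$. Note that $a/2\le\Theta(a)\le a$ for $a\ge0$. Let $\nu\ge0$ be the least number such that $t+\Theta(g-\nu)\le\Psi$ on $B(z,5r)$.

Suppose that $\nu>0$. Then equality holds at some $x$ with $a=g(x)-\nu\ge0$, and $x$ must lie in the annulus. By convexity,
\[
Q\Psi(x)-\Psi(x)\ge cs^2(1+a+Cs)^{-1-\gamma}\ge cs^{1-\gamma}(1+a)^{-1-\gamma}.
\]
On the other hand $\Psi(x)\ge\max(1,a/2)$, so $b(\Psi(x))\le C(1+a)^{-1-\gamma}$. For large $s$ this contradicts \eqref{e:super}. Hence $\nu=0$ and $\Psi\ge t+g/2$ on $B(z,3r)$.
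\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:lip}]
Let $L$ be the supremum of $|\Psi(x)-\Psi(y)|$ over neighbors, and fix a pair $x,y$ for which this difference is at least $L/2$. Choose constants $\epsilon$ small, then $K$ large, then $r_1$ large, and suppose that $L$ is larger still. Put
\[
D=\Psi(x)-O(x),\qquad r=\max(r_1,KD/L),\qquad t=(O(x)-8r)_+ .
\]
Then $\Psi\ge t$ on $B(x,7r)$.

Suppose that $\Psi(z)\ge t+\epsilon Lr$ for some $z\in B(x,2r)$. Then $\Psi\ge t+\epsilon Lr/2$ on $B(z,\epsilon r/4)$, and Lemma~\ref{l:harnack} gives $\Psi(x)\ge t+c(\epsilon)Lr$. This contradicts $\Psi(x)-t\le(L/K+8)r$. So the oscillation of $\Psi$ on $B(x,2r)$ is at most $\epsilon Lr$.

If $r=r_1$, the last term in \eqref{e:diff} is at most $Cr_1$. Otherwise $D=Lr/K$, and $\Psi\ge t+D/2$ on $B(x,r/(4K))$. Lemma~\ref{l:harnack} then gives $\Psi\ge t+c(K)Lr$ on $B(x,r)$, whereas $O\le t+9r$ there. So equality holds in \eqref{e:super} on this ball, and $|Q\Psi-\Psi|\le C(c(K)Lr)^{-1-\gamma}\le1/r$.

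In both cases \eqref{e:diff} gives $L/2\le C\epsilon L+Cr_1$. For small $\epsilon$ this bounds $L$.
\end{proof}

\end{document}
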